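\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\eps}{\varepsilon}

\title{Finite Presentability is not a Profinite Invariant of Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setlength{\baselineskip}{16pt}

\section*{Abstract}

In 1986, Platonov and Tavgen found two finitely generated residually finite groups with the same finite quotients, only one of which is finitely presented. Their example and its successors rely on groups with non-abelian free subgroups. We show that the same phenomenon occurs among solvable groups, and in fact among torsion-free subgroups of $\GL_{11}(\Rb)$ of derived length three. We first give a criterion for finite presentability of groups of Abels type whose entries lie in bimodules. We then take the entries to be differential operators, so that the obstruction to finite presentability becomes a de Rham cohomology group. We finally use a differential equation that is solvable modulo every integer, but not globally, to change this obstruction without changing the finite quotients.

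\tableofcontents

\part{Introduction and Setup}

\section{Introduction}

Given a finitely generated residually finite group $\Gamma$, one would like to know which of its properties can be read off from its finite quotients. These quotients carry the same information as the profinite completion $\widehat{\Gamma}$ (\cite{DFPR82}), and a property that depends only on $\widehat{\Gamma}$ is called a profinite invariant. For example, being solvable of a given derived length is a profinite invariant, because it is expressed by a law.

Finite presentability is not. In 1986, Platonov and Tavgen (\cite{PT86}) constructed a finitely generated subgroup of a product of two free groups that has the same profinite completion as the product but is not finitely presented. Bridson and Reid (\cite{BR15}) later gave residually torsion-free nilpotent examples in which one group is finitely presented and the other has infinite second Betti number. Lubotzky (\cite{Lub14}) used arithmetic groups over function fields to show that none of the finiteness properties $\mathrm{F}_n$ is a profinite invariant, and further examples appear in \cite{BRS23}. In each of these constructions, the finitely presented group has a non-abelian free subgroup.

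For solvable groups, the evidence has been mixed. A finitely generated residually finite group with the same finite quotients as a polycyclic group is polycyclic (\cite{SW91}), hence finitely presented. Pickel (\cite{Pic74}) found infinitely many metabelian groups with the same finite quotients, but all of them are finitely presented. Nikolov and Segal (\cite{NS21}) found uncountably many solvable groups with the same finite quotients, but none of them is finitely presented: they map onto the lamplighter group, which is impossible for a finitely presented solvable group by \cite{BS80}.

This leaves the question of whether a solvable group's finite quotients determine if it has a finite presentation. To our knowledge, the answer was not known even for the larger class of amenable groups.

In this paper, we show that they do not, even for linear groups. The precise statement is in Section \ref{sec:results}, and it has the following consequence:

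\begin{cor}[of Theorem \ref{thm:main}]
There are finitely generated, torsion-free, solvable subgroups $\Gamma$ and $\Delta$ of $\GL_{11}(\Rb)$, of derived length three, such that $\widehat{\Gamma} \cong \widehat{\Delta}$, the group $\Gamma$ is finitely presented, and $H_2(\Delta,\Qb)$ is infinite-dimensional. In particular, $\Delta$ is not finitely presented.
\end{cor}

The difference between the two groups comes from a failure of the local-global principle. The equation
\begin{equation}\label{eq:ode}
2y\frac{dg}{dy}+g=0
\end{equation}
has no nonzero solution in $\Qb(y)$. Modulo an odd integer $n$, however, it has the invertible solution $y^{(n-1)/2}$. Thus finite rings do not distinguish it from the equation $dg/dy=0$, which does have a global solution. We attach a group to each of these equations, in such a way that a global solution forces infinitely many relations.

In Part \ref{part:presentations}, we supply the group theory. To a triangular system $M$ of bimodules, we associate a group $G(M)$ of $4 \times 4$ matrices and an explicit abelian group $K(M)$, and we prove:

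\begin{thm}[Corollary \ref{cor:criterion}]
If $M$ is admissible (Definition \ref{defn:admissible}), then $G(M)$ is finitely presented if and only if $K(M)$ is finitely generated.
\end{thm}

The groups $G(M)$ are modeled on those of Abels (\cite{Abe79}), who treated matrices over $\Zb[1/p]$. His argument was extended to other commutative rings by Remeslennikov and Strebel; see \cite[Theorem 1.2]{SR22} for a proof and the history. The commutator calculus in Part \ref{part:presentations} is of the same kind as theirs, and the device of inverting both $t$ and $1+t$ is due to Baumslag (\cite{Bau72}) and Remeslennikov. What we need beyond this is a bimodule whose left and right actions differ.

Abels' group also gives a near miss for our problem. Its center is $\Zb[1/p]$, its quotient by the central subgroup $\Zb$ is finitely presented, and its quotient by the whole center is not. The two quotients have the same finite images, but the first is not residually finite.

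In Part \ref{part:main}, we apply the criterion to systems of differential operators and compare the finite quotients of the resulting groups. In Part \ref{part:examples}, we write down the relations responsible for the failure of finite presentability, and we give a residually $p$ variant.

\subsection{Notation and Conventions}

For elements $g,h$ of a group, we set ${}^g h=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. Then
\begin{equation}\label{eq:comm}
[gg',h]={}^g[g',h]\,[g,h], \qquad [g,hh']=[g,h]\,{}^h[g,h'].
\end{equation}

We let $\Lambda=\Zb[1/2]$. For a variable $t$, we let $R_t=\Lambda[t,t^{-1},(1+t)^{-1}]$. Throughout the paper,
\[
R=R_x \otimes_\Lambda R_y \otimes_\Lambda R_z \subseteq \Qb(x,y,z),
\]
and $U \subseteq R^\times$ is the free abelian group generated by $2$, $x$, $1+x$, $y$, $1+y$, $z$, and $1+z$. Note that $U$ spans $R$ as an additive group.

We let $Q=U \times U$, and we identify $q=(u,v) \in Q$ with the diagonal matrix whose entries are $(q_1,q_2,q_3,q_4)=(1,u,v,1)$. If $P$ is a submonoid of $Q$, then $\Zb P$ denotes its monoid ring.

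We let $\Dc$ be the ring of additive endomorphisms of $R$ generated by $\partial_x$, $\partial_y$, and the multiplications by elements of $R$. We never differentiate with respect to $z$. The set $\Dc_n$ of operators of order at most $n$ is free as a left and as a right $R$-module, with basis $\{\partial_x^i\partial_y^j\}_{i+j \le n}$. For $b \in \Dc$ and $f \in R$, we write $bf \in \Dc$ for the composition of $b$ with multiplication by $f$, and $b(f) \in R$ for the value of $b$ at $f$.

\section{Groups of Triangular Matrices}

\subsection{Triangular Systems}

Set $S_1=S_4=\Zb$ and $S_2=S_3=R$.

\begin{defn}
A \emph{triangular system} $M$ consists of an $(S_i,S_j)$-bimodule $M_{ij}$ for each $1 \le i<j \le 4$, together with bimodule maps $M_{ij} \otimes_{S_j} M_{jk} \to M_{ik}$ for $i<j<k$, written as products. We require that $(ab)c=a(bc)$ for $a \in M_{12}$, $b \in M_{23}$, and $c \in M_{34}$.
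\end{defn}

The upper triangular matrices with diagonal entries in the $S_i$ and remaining entries in the $M_{ij}$ then form a ring. We let $G(M)$ be the following subgroup of its unit group:
\[
G(M)=\left\{
\begin{pmatrix}
1 & m_{12} & m_{13} & m_{14}\\
0 & u & m_{23} & m_{24}\\
0 & 0 & v & m_{34}\\
0 & 0 & 0 & 1
\end{pmatrix}
\;\middle|\; u,v \in U,\ m_{ij} \in M_{ij}\right\}.
\]

It is generated by $Q$ and the elementary matrices $\eps_{ij}(m)$ for $m \in M_{ij}$. The group $Q$ acts on $M_{ij}$ by $q \cdot m=q_i m q_j^{-1}$, and we have
\begin{equation}\label{eq:elementary}
\begin{gathered}
{}^q\eps_{ij}(m)=\eps_{ij}(q \cdot m), \qquad [\eps_{ij}(m),\eps_{jk}(m')]=\eps_{ik}(mm'),\\
[\eps_{ij}(m),\eps_{kl}(m')]=1 \quad \text{if } j \neq k \text{ and } i \neq l.
\end{gathered}
\end{equation}

\begin{defn}\label{defn:admissible}
We call $M$ \emph{admissible} if the following conditions hold:
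\begin{enumerate}[(i)]
\item The $R$-modules $M_{12}$, $M_{13}$, $M_{24}$, and $M_{34}$ are finitely generated.
\item The bimodule $M_{23}$ has a finite filtration by sub-bimodules such that each successive quotient is a finitely generated $R$-module on which the left and right actions agree.
\item The product maps $M_{12} \otimes_R M_{23} \to M_{13}$, $M_{23} \otimes_R M_{34} \to M_{24}$, and $M_{12} \otimes_R M_{24} \to M_{14}$ are surjective.
\end{enumerate}
\end{defn}

\subsection{Universal Corners}

Once the other five bimodules and their products are fixed, there is a universal choice for the corner $M_{14}$.

\begin{defn}
The \emph{universal corner} $Z(M)$ is the quotient of
\[
(M_{12} \otimes_R M_{24}) \oplus (M_{13} \otimes_R M_{34})
\]
by the subgroup generated by all $(a \otimes bc,\,-ab \otimes c)$ with $a \in M_{12}$, $b \in M_{23}$, and $c \in M_{34}$. We let $\widetilde{M}$ be the triangular system obtained from $M$ by replacing $M_{14}$ with $Z(M)$, using the tautological products into $Z(M)$. We let $K(M)$ be the kernel of the multiplication map $Z(M) \to M_{14}$.
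\end{defn}

If $M$ is admissible, then $Z(M) \to M_{14}$ is surjective, so there is a central extension
\begin{equation}\label{eq:central}
1 \to K(M) \to G(\widetilde{M}) \to G(M) \to 1.
\end{equation}

\subsection{Systems of Differential Operators}

For $\alpha \in \Lambda$, consider the commuting operators
\[
A=\partial_x+1, \qquad B_\alpha=\partial_y+\frac{\alpha}{y}.
\]
We write $B$ for $B_\alpha$ when $\alpha$ is understood. As $A^iB^j$ differs from $\partial_x^i\partial_y^j$ by terms of lower order, the operators $A^iB^j$ with $i+j \le n$ form a basis of $\Dc_n$ as a right $R$-module.

\begin{defn}\label{defn:gamma}
We let $M^\alpha$ be the triangular system with
\begin{align*}
M_{12}&=AR+BR \subseteq \Dc_1, & M_{13}&=A\Dc_1+B\Dc_1 \subseteq \Dc_2, & M_{14}&=A(R)+B(R) \subseteq R,\\
M_{23}&=\Dc_1, & M_{24}&=R, & M_{34}&=R.
\end{align*}
The product $M_{12} \otimes_R M_{23} \to M_{13}$ is composition of operators, and the other three products apply an operator to an element of $R$. We set
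\[
\Gamma_\alpha=G(M^\alpha), \qquad K_\alpha=K(M^\alpha).
\]
\end{defn}

\begin{lemma}\label{lemma:admissible}
The system $M^\alpha$ is admissible. The right $R$-modules $M_{12}$ and $M_{13}$ are free, with bases $(A,B)$ and $(A,B,A^2,AB,B^2)$, respectively.
\end{lemma}

\begin{proof}
The second statement follows from $\Dc_1=R \oplus AR \oplus BR$ and $AB=BA$, and it gives condition (i). For (ii), use the filtration $\Dc_0 \subseteq \Dc_1$, noting that $fb-bf \in \Dc_0$ for $f \in R$ and $b \in \Dc_1$. Condition (iii) is immediate from the definition.
\end{proof}

\section{Statements of Results}\label{sec:results}

The problem described in the introduction is the following:

\begin{quest}\label{quest:solvable}
Let $\Gamma$ and $\Delta$ be finitely generated, residually finite, solvable groups with $\widehat{\Gamma} \cong \widehat{\Delta}$. If $\Gamma$ is finitely presented, must $\Delta$ be finitely presented?
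\end{quest}

A finitely presented group is of type $\FP_2$, and a group of type $\FP_2$ has finitely generated second homology. One might therefore hope at least for a weaker conclusion under a stronger hypothesis:

\begin{quest}\label{quest:linear}
Suppose in addition that $\Gamma$ and $\Delta$ are linear in characteristic $0$. If $\Gamma$ is finitely presented, must $H_2(\Delta,\Qb)$ be finite-dimensional?
\end{quest}

The groups of Definition \ref{defn:gamma} answer both.

\begin{thm}[Corollary \ref{cor:dichotomy}, Corollary \ref{cor:profinite}, and Proposition \ref{prop:linear}]\label{thm:main}
Let $\alpha$ range over $\Zb[1/2]$.
\begin{enumerate}[(i)]
\item Each $\Gamma_\alpha$ is finitely generated, torsion-free, and solvable of derived length three. It embeds in $\GL_{11}(\Rb)$ and is residually finite.
\item The profinite completions $\widehat{\Gamma}_\alpha$ are all isomorphic.
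\item If $\alpha \notin \Zb$, then $\Gamma_\alpha$ is finitely presented.
\item If $\alpha \in \Zb$, then $H_2(\Gamma_\alpha,\Qb)$ is infinite-dimensional.
\end{enumerate}
In particular, $\Gamma=\Gamma_{1/2}$ and $\Delta=\Gamma_0$ give a negative answer to Questions \ref{quest:solvable} and \ref{quest:linear}.
\end{thm}

Thus neither finite presentability, nor type $\FP_2$, nor finiteness of the second Betti number is a profinite invariant of solvable groups.

\begin{rem}
Each variable has its own purpose. The variable $y$ carries equation \eqref{eq:ode} and decides whether $K_\alpha$ vanishes. The variable $x$ makes $K_\alpha$ divisible, so that it dies in every finite quotient. The variable $z$ only serves to make $K_0$ infinite-dimensional.
\end{rem}

\begin{rem}
Our argument does not address groups of derived length two, or the properties $\mathrm{F}_n$ for $n \ge 3$.
\end{rem}

\part{Finite Presentations via Universal Corners}\label{part:presentations}

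In this part, we fix an admissible system $M$ and prove that $G(\widetilde{M})$ is finitely presented.

\section{Metabelian Subgroups}

Let $I=\{12,13,23,24,34\}$ be the set of positions above the diagonal other than the corner. For $s=ij \in I$, define a surjection $w_s \colon Q \to U$ by $w_s(q)=q_iq_j^{-1}$. For $q=(u,v)$, this means
\[
w_{12}(q)=u^{-1}, \quad w_{13}(q)=v^{-1}, \quad w_{23}(q)=uv^{-1}, \quad w_{24}(q)=u, \quad w_{34}(q)=v.
\]

\begin{lemma}\label{lemma:fg}
Let $s \in I$, and let $P \subseteq Q$ be a submonoid such that $w_s(P)$ spans $R$ additively. Then $M_s$ is a finitely generated $\Zb P$-module.
\end{lemma}

\begin{proof}
By admissibility, $M_s$ has a finite filtration by $Q$-submodules in which each successive quotient is a finitely generated $R$-module, with $q$ acting as multiplication by $w_s(q)$. (For $s \neq 23$, the filtration has one step.) Each quotient is finitely generated over $\Zb P$, so $M_s$ is as well.
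\end{proof}

For a homomorphism $\chi \colon Q \to \Rb$, let $Q_\chi=\{q \in Q \mid \chi(q) \ge 0\}$. We use the following criterion.

\begin{thm}[Bieri--Strebel \cite{BS80}]\label{thm:bs}
Let $L$ be a finitely generated $\Zb Q$-module. Suppose that for every nonzero homomorphism $\chi \colon Q \to \Rb$, the module $L$ is finitely generated over $\Zb Q_\chi$ or over $\Zb Q_{-\chi}$. Then $L \rtimes Q$ is finitely presented.
\end{thm}

\begin{prop}\label{prop:metabelian}
For each $s \in I$, the group $M_s \rtimes Q$ is finitely presented.
\end{prop}

\begin{proof}
Extend $w_s$ to a surjective ring homomorphism $w \colon \Zb Q \to R$, and let $\chi \neq 0$. We claim that, after possibly replacing $\chi$ by $-\chi$, there is $\lambda \in \Zb Q$ such that $w(\lambda)=1$ and $\chi$ is positive on the support of $\lambda$.

If $\chi$ is nonzero on $\ker w_s$, we take $\lambda$ to be an element of $\ker w_s$ on which $\chi$ is positive. Otherwise $\chi=\psi \circ w_s$ for a nonzero homomorphism $\psi \colon U \to \Rb$, and it is enough to write $1 \in R$ as an integer combination of elements of $U$ on which $\psi$ is positive.

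If $\psi(2) \neq 0$, we may assume $\psi(2)<0$ and use $1=2^{-1}+2^{-1}$. If $\psi(2)=0$, there is $t \in \{x,y,z\}$ for which the three numbers $\psi(1)$, $\psi(t)$, $\psi(1+t)$ are not all equal. Their minimum or their maximum is then attained exactly once, and after changing sign we may assume that the minimum is attained only at $u \in \{1,t,1+t\}$. Dividing the relation $1+t-(1+t)=0$ by $u$ expresses $1$ as a signed sum of two elements of $U$ on which $\psi$ is positive. This proves the claim.

For any $q \in Q$, we now have $q\lambda^n \in \Zb Q_\chi$ for large $n$, and $w(q\lambda^n)=w(q)$. Hence $w_s(Q_\chi)$ spans $R$. We conclude by Lemma \ref{lemma:fg} and Theorem \ref{thm:bs}.
\end{proof}

\section{Generators and Relations}

Let $F(M)$ be the free product of the five groups $M_s \rtimes Q$, for $s \in I$, amalgamated along $Q$. It is finitely presented, by Proposition \ref{prop:metabelian} and the finite generation of $Q$. We write $e_s \colon M_s \to F(M)$ for the inclusions, and we keep this notation in any quotient of $F(M)$.

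\begin{defn}\label{defn:E}
We let $E(M)$ be the quotient of $F(M)$ by the following relations:
\begin{enumerate}
\item[(R1)] $[e_s(m),e_t(m')]=1$ for all $m \in M_s$ and $m' \in M_t$, whenever $\{s,t\}$ is one of
\[
\{12,13\},\quad \{12,34\},\quad \{13,23\},\quad \{13,24\},\quad \{23,24\},\quad \{24,34\}.
\]
\item[(R2)] $[e_{12}(a),e_{23}(b)]=e_{13}(ab)$ for all $a \in M_{12}$ and $b \in M_{23}$.
\item[(R3)] $[e_{23}(b),e_{34}(c)]=e_{24}(bc)$ for all $b \in M_{23}$ and $c \in M_{34}$.
\end{enumerate}
\end{defn}

The only pairs of positions that do not occur here are $\{12,24\}$ and $\{13,34\}$, which we call \emph{opposite}.

\subsection{Reduction to Finitely Many Relations}

We say that a subset $X \subseteq M_s \times M_t$ is \emph{saturated} if it is stable under the diagonal action of $Q$, and all of its slices $\{m' \mid (m,m') \in X\}$ and $\{m \mid (m,m') \in X\}$ are subgroups.

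\begin{lemma}\label{lemma:saturated}
Let $s,t \in I$ be distinct and not opposite. Then $M_s \times M_t$ has a finite subset that lies in no proper saturated subset.
\end{lemma}

\begin{proof}
We may assume $s \neq 23$, so that $P=\ker w_s$ acts trivially on $M_s$. If $s \in \{12,24\}$, then $P=1 \times U$ and $t \in \{13,23,34\}$. If $s \in \{13,34\}$, then $P=U \times 1$ and $t \in \{12,23,24\}$. In both cases, $w_t(P)=U$. By Lemma \ref{lemma:fg}, we may choose a finite set $X_s$ generating $M_s$ over $\Zb Q$ and a finite set $X_t$ generating $M_t$ over $\Zb P$.

Let $X$ be a saturated subset containing $X_s \times X_t$. For $m \in X_s$, the slice of $X$ at $m$ is a $P$-stable subgroup of $M_t$ containing $X_t$, so it is all of $M_t$. The set of $m$ with $\{m\} \times M_t \subseteq X$ is therefore a $Q$-stable subgroup of $M_s$ containing $X_s$, so it is all of $M_s$.
\end{proof}

\begin{prop}\label{prop:E_fp}
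The group $E(M)$ is finitely presented.
\end{prop}

\begin{proof}
In any quotient of $F(M)$, the set of $(m,m') \in M_s \times M_t$ for which $e_s(m)$ commutes with $e_t(m')$ is saturated. By Lemma \ref{lemma:saturated}, finitely many of the relations (R1) imply all of them.

Now consider any quotient of $F(M)$ in which (R1) holds, and let $X$ be the set of $(a,b)$ that satisfy (R2) in this quotient. It is $Q$-stable because $(q \cdot a)(q \cdot b)=q \cdot (ab)$. Since $e_{13}(M_{13})$ commutes with $e_{12}(M_{12})$ and $e_{23}(M_{23})$, the identities \eqref{eq:comm} show that the slices of $X$ are closed under addition and negation. Thus $X$ is saturated, and by Lemma \ref{lemma:saturated}, finitely many of the relations (R2) imply all of them.

The same argument applies to (R3), as $e_{24}(M_{24})$ commutes with $e_{23}(M_{23})$ and $e_{34}(M_{34})$.
\end{proof}

\subsection{Recovering the Corner}

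We imposed no relations on the opposite pairs. We now show that the correct ones hold automatically.

\begin{lemma}\label{lemma:central}
For $a \in M_{12}$, $b \in M_{23}$, and $c \in M_{34}$, we have
\begin{equation}\label{eq:jacobi}
[e_{12}(a),e_{24}(bc)]=[e_{13}(ab),e_{34}(c)]
\end{equation}
in $E(M)$, and this element is central.
\end{lemma}

\begin{proof}
Set $g=e_{12}(a)$, $h=e_{23}(b)$, and $k=e_{34}(c)$. Let $p=[g,h]=e_{13}(ab)$ and $r=[h,k]=e_{24}(bc)$. By (R1), $g$ commutes with $k$, and $r$ commutes with both $p$ and $k$. Therefore
\[
{}^g r=[{}^g h,k]=[ph,k]={}^p r\,[p,k]=[p,k]\,r,
\]
which says that $[g,r]=[p,k]$. This is \eqref{eq:jacobi}.

Both $g$ and $r$ commute with $e_{13}(M_{13})$, $e_{34}(M_{34})$, and $1 \times U$, so the left side of \eqref{eq:jacobi} does too. Similarly, the right side commutes with $e_{12}(M_{12})$, $e_{24}(M_{24})$, and $U \times 1$. It remains to consider $h'=e_{23}(b')$. We have ${}^{h'}r=r$ and ${}^{h'}g=p'g$, where $p'=e_{13}(-ab')$. As $p'$ commutes with $g$ and $r$, we get ${}^{h'}[g,r]=[p'g,r]=[g,r]$.
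\end{proof}

\begin{lemma}\label{lemma:e14}
There is a homomorphism $e_{14}$ from $Z(M)$ to the center of $E(M)$ such that
\[
e_{14}(a \otimes d,0)=[e_{12}(a),e_{24}(d)], \qquad e_{14}(0,m \otimes c)=[e_{13}(m),e_{34}(c)].
\]
\end{lemma}

\begin{proof}
By admissibility, every $d \in M_{24}$ is a sum of products $bc$. Lemma \ref{lemma:central} and \eqref{eq:comm} then show that $\langle a,d \rangle=[e_{12}(a),e_{24}(d)]$ is central for all $a$ and $d$. By \eqref{eq:comm} again, this pairing is bi-additive. Conjugating $\langle au,d\rangle$ by $(u,1) \in Q$ gives $\langle au,d \rangle=\langle a,ud \rangle$ for $u \in U$. As $U$ spans $R$, the pairing factors through $M_{12} \otimes_R M_{24}$.

In the same way, $[e_{13}(m),e_{34}(c)]$ defines a homomorphism from $M_{13} \otimes_R M_{34}$ to the center. By \eqref{eq:jacobi}, the two homomorphisms together factor through $Z(M)$.
\end{proof}

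\begin{thm}\label{thm:presentation}
There is an isomorphism $\pi \colon E(M) \to G(\widetilde{M})$ that is the identity on $Q$ and sends $e_s(m)$ to $\eps_s(m)$. In particular, $G(\widetilde{M})$ is finitely presented.
\end{thm}

\begin{proof}
By \eqref{eq:elementary}, there is such a homomorphism $\pi$, and it satisfies $\pi \circ e_{14}=\eps_{14}$. It is therefore surjective.

Let $N \subseteq E(M)$ be the subgroup generated by the $e_s(M_s)$ for $s \in I$. It is normalized by $Q$, so $E(M)=NQ$. By (R1) and Lemma \ref{lemma:e14}, the subgroups $e_{13}(M_{13})$ and $e_{24}(M_{24})$ become central in $N/e_{14}(Z(M))$. Once we also divide by these two subgroups, the quotient is abelian by (R1)--(R3). Hence every element of $E(M)$ has the form
\[
e_{12}(m_{12})\,e_{23}(m_{23})\,e_{34}(m_{34})\,e_{13}(m_{13})\,e_{24}(m_{24})\,e_{14}(m_{14})\,q.
\]
Suppose $\pi$ sends this element to the identity matrix. The diagonal shows that $q=1$, and the entries just above it show that $m_{12}$, $m_{23}$, and $m_{34}$ vanish. The three remaining entries are then $m_{13}$, $m_{24}$, and $m_{14}$, so these vanish too. Thus $\pi$ is injective. The last statement follows from Proposition \ref{prop:E_fp}.
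\end{proof}

\begin{cor}\label{cor:criterion}
The group $G(M)$ is finitely generated, and there is a surjection
\[
H_2(G(M),\Zb) \to K(M).
\]
Furthermore, $G(M)$ is finitely presented if and only if $K(M)$ is finitely generated.
\end{cor}

\begin{proof}
By Theorem \ref{thm:presentation} and \eqref{eq:central}, the group $G(M)$ is finitely generated, and it is finitely presented whenever $K(M)$ is finitely generated. The five-term exact sequence (\cite[\S VII.6]{Bro82}) of the central extension \eqref{eq:central} contains
\[
H_2(G(M),\Zb) \to K(M) \to H_1(G(\widetilde{M}),\Zb).
\]
The second map is zero, because $\eps_{14}(Z(M))$ is generated by commutators. This gives the surjection. If $G(M)$ is finitely presented, then $H_2(G(M),\Zb)$ is finitely generated, and hence so is $K(M)$.
\end{proof}

\part{Main Result via Differential Operators}\label{part:main}

We now return to the systems $M^\alpha$, to which Part \ref{part:presentations} applies by Lemma \ref{lemma:admissible}.

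\section{The Obstruction as de Rham Cohomology}

\subsection{Computing the Universal Corner}

Fix $\alpha \in \Lambda$, and consider the complex
\begin{equation}\label{eq:derham}
R \xrightarrow{\;h \,\mapsto\, (B(h),\,-A(h))\;} R^2 \xrightarrow{\;(f,g) \,\mapsto\, A(f)+B(g)\;} R.
\end{equation}
Up to signs and the order of coordinates, this is the de Rham complex in the variables $x,y$ of the connection $d+dx+\alpha\,dy/y$. We let $C$ be the cokernel of the first map, and we write $\overline{(f,g)} \in C$ for the class of $(f,g)$.

\begin{prop}\label{prop:corner}
There is an isomorphism $C \cong Z(M^\alpha)$ that identifies $K_\alpha$ with the middle cohomology of \eqref{eq:derham}.
\end{prop}

\begin{proof}
Since $M_{24}=M_{34}=R$, the group $Z(M^\alpha)$ is the quotient of $M_{12} \oplus M_{13}$ by the elements $(a\,b(c),\,-abc)$. Here $bc$ is again an element of $\Dc_1$, and its value at $1$ is $b(c)$. So $Z(M^\alpha)$ is defined by the relations
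\begin{equation}\label{eq:corner}
(a\,b(1),\,0)=(0,\,ab) \qquad (a \in M_{12},\ b \in \Dc_1).
\end{equation}

Define $\iota \colon R^2 \to Z(M^\alpha)$ by $\iota(f,g)=(Af+Bg,\,0)$. By \eqref{eq:corner}, we have
\[
(0,\,Ab+Bb')=\iota(b(1),b'(1)) \qquad (b,b' \in \Dc_1).
\]
It follows that $\iota$ is surjective. Taking $b=Bh$ and $b'=-Ah$, we also see that $\iota$ factors through $C$.

In the other direction, define $\theta \colon M_{13} \to C$ by $\theta(Ab+Bb')=\overline{(b(1),b'(1))}$. To see that this is well-defined, suppose $Ab+Bb'=0$, and write $b=f_0+Af_1+Bf_2$ and $b'=g_0+Ag_1+Bg_2$. Then
\[
Af_0+Bg_0+A^2f_1+AB(f_2+g_1)+B^2g_2=0.
\]
By Lemma \ref{lemma:admissible}, we get $b=Bh$ and $b'=-Ah$ with $h=f_2$, so $(b(1),b'(1))$ is zero in $C$.

For $a=Af+Bg$ and $b \in \Dc_1$, both $\theta(ab)$ and $\theta(a\,b(1))$ equal $\overline{(f\,b(1),\,g\,b(1))}$. As $M_{12} \subseteq M_{13}$, the rule $(a,m) \mapsto \theta(a+m)$ therefore defines a homomorphism $Z(M^\alpha) \to C$. It is a left inverse of the surjection $C \to Z(M^\alpha)$ induced by $\iota$, so the latter is an isomorphism.

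Finally, the multiplication map $Z(M^\alpha) \to M_{14}$ sends $\iota(f,g)$ to $A(f)+B(g)$.
\end{proof}

\subsection{Computing the Cohomology}

Let $V=R_x/A(R_x)$. The next lemma is an instance of the standard fact that a connection with invertible $p$-curvature has no cohomology modulo $p$.

\begin{lemma}\label{lemma:V}
The operator $A$ is injective on $R$, and $V$ is a nonzero $\Qb$-vector space.
\end{lemma}

\begin{proof}
Applying $\partial_x$ lowers the degree in $x$ of a nonzero rational function, so $\partial_x(f)=-f$ forces $f=0$.

Let $p$ be an odd prime. On $R_x/pR_x$, the operator $\partial_x^p$ is a derivation that kills $x$, so it is zero. Thus $A^p=\partial_x^p+1=1$, and $A$ is bijective on $R_x/pR_x$. Applying the snake lemma to the action of $A$ on
\[
0 \to R_x \xrightarrow{p} R_x \to R_x/pR_x \to 0
\]
shows that multiplication by $p$ is bijective on $V$. As $2$ is invertible in $\Lambda$, it follows that $V$ is a $\Qb$-vector space.

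If $f \in R_x$ is regular at $x=0$, then so is $A(f)$. If $f$ has a pole there of order $n \ge 1$, then $A(f)$ has a pole of order $n+1 \ge 2$. Hence $1/x \notin A(R_x)$, and $V \neq 0$.
\end{proof}

\begin{prop}\label{prop:K}
If $\alpha \notin \Zb$, then $K_\alpha=0$. If $\alpha \in \Zb$, then $K_\alpha$ is an infinite-dimensional $\Qb$-vector space.
\end{prop}

\begin{proof}
By Proposition \ref{prop:corner}, the rule $\overline{(f,g)} \mapsto g$ maps $K_\alpha$ onto the kernel of $B$ acting on $R/A(R)$. This map is also injective. Indeed, if $A(f)+B(g)=0$ and $g=-A(h)$, then $A(f-B(h))=0$, so $f=B(h)$ by Lemma \ref{lemma:V}.

We have $R/A(R)=V \otimes_\Lambda R_y \otimes_\Lambda R_z$, with $B$ acting on the middle factor. By Lemma \ref{lemma:V}, the module $V \otimes_\Lambda R_z$ is an infinite-dimensional $\Qb$-vector space, and in particular it is flat over $\Lambda$. Therefore
\begin{equation}\label{eq:K}
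K_\alpha \cong V \otimes_\Lambda \ker(B_\alpha \colon R_y \to R_y) \otimes_\Lambda R_z.
\end{equation}

Suppose $g \in R_y$ is nonzero and $y\,\partial_y(g)+\alpha g=0$. If $g$ has order $n$ at $y=0$, then the coefficient of $y^n$ gives $n+\alpha=0$. So the kernel in \eqref{eq:K} vanishes if $\alpha \notin \Zb$. If $\alpha \in \Zb$, the kernel is torsion-free and contains $y^{-\alpha}$, which proves the second statement.
\end{proof}

\begin{cor}\label{cor:dichotomy}
Every $\Gamma_\alpha$ is finitely generated. If $\alpha \notin \Zb$, it is finitely presented, and if $\alpha \in \Zb$, then $H_2(\Gamma_\alpha,\Qb)$ is infinite-dimensional.
\end{cor}

\begin{proof}
Combine Corollary \ref{cor:criterion} and Proposition \ref{prop:K}.
\end{proof}

\section{Finite Quotients}

We write $E_\alpha=E(M^\alpha)$. By Theorem \ref{thm:presentation} and \eqref{eq:central}, we have $\Gamma_\alpha=E_\alpha/K_\alpha$. We will show that $E_\alpha$ depends only on $\alpha$ modulo $\Zb$, while its quotients of order $n$ depend only on $\alpha$ modulo $n\Lambda$.

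\begin{lemma}\label{lemma:shift}
For $k \in \Zb$, the systems $M^\alpha$ and $M^{\alpha+k}$ are isomorphic. Hence $E_\alpha \cong E_{\alpha+k}$.
\end{lemma}

\begin{proof}
In $\Dc$, we have $y^{-k}A=Ay^{-k}$ and $y^{-k}B_\alpha=B_{\alpha+k}y^{-k}$. Left multiplication by $y^{-k}$ therefore maps $M^\alpha_{1j}$ bijectively onto $M^{\alpha+k}_{1j}$ for $j=2,3,4$. These maps, together with the identity on the other three bimodules, respect all module structures and products.
\end{proof}

\begin{lemma}\label{lemma:congruence}
Let $H$ be a finite group of order $n$, and let $\alpha,\beta \in \Lambda$ satisfy $\alpha-\beta \in n\Lambda$. Then $H$ is a quotient of $E_\alpha$ if and only if it is a quotient of $E_\beta$.
\end{lemma}

\begin{proof}
Use the bases of Lemma \ref{lemma:admissible} to identify $M^\alpha_{12}$ with $R^2$ and $M^\alpha_{13}$ with $R^5$. These are identifications of right $R$-modules, hence of $Q$-modules. They identify all of the groups $F(M^\alpha)$ with a single group $F$, in such a way that the relations (R1) and (R3) do not depend on $\alpha$.

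It remains to examine (R2). For $b \in \Dc_1$, write $b=\rho_0(b)+\partial_x\,\rho_1(b)+\partial_y\,\rho_2(b)$ as an operator, with $\rho_i(b) \in R$. Then
\[
b=\sigma_\alpha(b)+A\,\rho_1(b)+B_\alpha\,\rho_2(b), \qquad \text{where } \sigma_\alpha(b)=\rho_0(b)-\rho_1(b)-\alpha y^{-1}\rho_2(b).
\]
The product $(Af+B_\alpha g)b$ therefore has coordinates
\[
\mu_\alpha((f,g),b)=\bigl(\sigma_\alpha(fb),\ \sigma_\alpha(gb),\ \rho_1(fb),\ \rho_2(fb)+\rho_1(gb),\ \rho_2(gb)\bigr) \in R^5.
\]
In particular, $\mu_\alpha-\mu_\beta$ takes values in $(\alpha-\beta)R^5 \subseteq nR^5$.

Any homomorphism $F \to H$ kills $e_{13}(nR^5)$, since this subgroup consists of $n$th powers. Such a homomorphism thus respects (R2) for $\alpha$ if and only if it respects (R2) for $\beta$. In other words, it factors through $E_\alpha$ if and only if it factors through $E_\beta$.
\end{proof}

\begin{cor}\label{cor:profinite}
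For all $\alpha,\beta \in \Lambda$, we have $\widehat{\Gamma}_\alpha \cong \widehat{\Gamma}_\beta$.
\end{cor}

\begin{proof}
Let $H$ be a finite quotient of $\Gamma_\alpha$, and hence of $E_\alpha$, and let $n$ be its order. As $\Zb \to \Lambda/n\Lambda$ is surjective, there is $k \in \Zb$ with $\alpha-(\beta+k) \in n\Lambda$. By Lemmas \ref{lemma:congruence} and \ref{lemma:shift}, the group $H$ is a quotient of $E_{\beta+k} \cong E_\beta$. By Proposition \ref{prop:K}, the group $K_\beta$ is divisible, so its image in $H$ is trivial. Thus $H$ is a quotient of $\Gamma_\beta$.

By symmetry, $\Gamma_\alpha$ and $\Gamma_\beta$ have the same finite quotients. Finitely generated groups with the same finite quotients have isomorphic profinite completions by \cite{DFPR82}.
\end{proof}

\section{Linearity}

It remains to check that the groups $\Gamma_\alpha$ are residually finite, which is the step at which the quotient of Abels' group in the introduction fails. Because our operators have bounded order, they can be replaced by matrices of bounded size.

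\begin{prop}\label{prop:linear}
Each $\Gamma_\alpha$ is torsion-free and solvable of derived length three. It embeds in $\GL_{11}(R)$, hence in $\GL_{11}(\Rb)$, and it is residually finite.
\end{prop}

\begin{proof}
Let $N \subseteq \Gamma_\alpha$ be the subgroup of matrices with trivial diagonal, and let $N_1 \subseteq N$ be defined by $m_{12}=m_{23}=m_{34}=0$. The groups $\Gamma_\alpha/N$, $N/N_1$, and $N_1$ are abelian and torsion-free. So $\Gamma_\alpha$ is torsion-free, of derived length at most three.

For each $s \in I$, there is $q=(2^i,2^j)$ acting on $M_s$ as multiplication by $2$, and then $[q,\eps_s(m)]=\eps_s(m)$. The derived subgroup therefore contains the non-commuting elements $\eps_{12}(A)$ and $\eps_{23}(1)$, so the derived length is exactly three.

Next, let $W=\Dc_0 \oplus \Dc_1 \oplus \Dc_2 \oplus R$, which is a free left $R$-module of rank $1+3+6+1=11$. We view its elements as row vectors. Right multiplication by a matrix in $\Gamma_\alpha$ sends $(b_0,b_1,b_2,f)$ to
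\[
\bigl(b_0,\ \ b_0m_{12}+b_1u,\ \ b_0m_{13}+b_1m_{23}+b_2v,\ \ b_0(m_{14})+b_1(m_{24})+b_2(m_{34})+f\bigr).
\]
This lies in $W$, since $m_{12},m_{23} \in \Dc_1$ and $m_{13} \in \Dc_2$. We obtain a right action of $\Gamma_\alpha$ on $W$ by automorphisms of left $R$-modules. It is faithful, because the first three rows of a matrix are the images of $(1,0,0,0)$, $(0,1,0,0)$, and $(0,0,1,0)$. Thus $\Gamma_\alpha$ embeds in $\GL_{11}(R)$.

Sending $x,y,z$ to algebraically independent real numbers embeds $R$ in $\Rb$. Finally, a finitely generated linear group is residually finite by Mal'cev's theorem (\cite{Mal40}).
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\part{Examples}\label{part:examples}

\section{Explicit Relations and a Variant}

\subsection{The Missing Relations}

We can say exactly which relations must be added to the finitely presented group $E_0$ in order to obtain $\Gamma_0$. Since $B_0=\partial_y$, formula \eqref{eq:K} shows that $K_0$ consists of the commutators
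\[
[e_{12}(\partial_y),\,e_{24}(g)], \qquad g \in R_x \otimes_\Lambda R_z,
\]
and such a commutator is trivial in $E_0$ if and only if $g \in A(R_x \otimes_\Lambda R_z)$. For instance, the functions $g=z^k/x$ with $k \ge 0$ give linearly independent elements of $K_0$.

These commutators vanish in $\Gamma_0$ because $\partial_y(g)=0$. The corresponding relations in $\Gamma_{1/2}$ would involve the functions $y^{-1/2}g$, which do not lie in $R$ when $g \neq 0$.

\subsection{Residually $p$ Examples}

Passing to congruence subgroups, as in \cite[\S 4]{Lub14}, gives examples that are also residually nilpotent.

\begin{cor}
For every odd prime $p$, there are finitely generated solvable subgroups $\Gamma$ and $\Delta$ of $\GL_{11}(\Rb)$, both residually finite $p$-groups, such that $\widehat{\Gamma} \cong \widehat{\Delta}$, the group $\Gamma$ is finitely presented, and $\Delta$ is not of type $\FP_2$.
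\end{cor}

\begin{proof}
The ideal $\mathfrak{m}=(p,x-1,y-1,z-1)$ of $R$ has residue field $\Fb_p$, and $\bigcap_k \mathfrak{m}^k=0$ because $R$ is a Noetherian domain. The kernel $J$ of $\GL_{11}(R) \to \GL_{11}(\Fb_p)$ is therefore residually a finite $p$-group.

Identify $\widehat{\Gamma}_{1/2}$ with $\widehat{\Gamma}_0$ by Corollary \ref{cor:profinite}, and let $O$ be the intersection of the closures of $\Gamma_{1/2} \cap J$ and $\Gamma_0 \cap J$. This is an open subgroup. The groups $\Gamma=\Gamma_{1/2} \cap O$ and $\Delta=\Gamma_0 \cap O$ are contained in $J$, and each has profinite completion $O$. They have finite index in $\Gamma_{1/2}$ and $\Gamma_0$, respectively. A group is finitely presented, or of type $\FP_2$, if and only if a given subgroup of finite index is, so the result follows from Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{DFPR82}

\bibitem[Abe79]{Abe79}
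H.~Abels, \emph{An example of a finitely presented solvable group}, Homological Group Theory (Durham, 1977), London Math. Soc. Lecture Note Ser. 36, Cambridge University Press, 1979, 205--211.

\bibitem[Bau72]{Bau72}
G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem[BS80]{BS80}
R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) \textbf{41} (1980), 439--464.

\bibitem[BR15]{BR15}
M.~R. Bridson and A.~W. Reid, \emph{Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag}, Int. Math. Res. Not. IMRN (2015), no.~8, 2111--2140.

\bibitem[BRS23]{BRS23}
M.~R. Bridson, A.~W. Reid, and R.~Spitler, \emph{Absolute profinite rigidity, direct products, and finite presentability}, arXiv:2312.06058, 2023.

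\bibitem[Bro82]{Bro82}
K.~S. Brown, \emph{Cohomology of Groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[DFPR82]{DFPR82}
J.~D. Dixon, E.~W. Formanek, J.~C. Poland, and L.~Ribes, \emph{Profinite completions and isomorphic finite quotients}, J. Pure Appl. Algebra \textbf{23} (1982), 227--231.

\bibitem[Lub14]{Lub14}
A.~Lubotzky, \emph{Finiteness properties and profinite completions}, Bull. Lond. Math. Soc. \textbf{46} (2014), 103--110.

\bibitem[Mal40]{Mal40}
A.~I. Mal'cev, \emph{On isomorphic matrix representations of infinite groups}, Mat. Sbornik \textbf{8(50)} (1940), 405--422.

\bibitem[NS21]{NS21}
N.~Nikolov and D.~Segal, \emph{Constructing uncountably many groups with the same profinite completion}, arXiv:2107.08877, 2021.

\bibitem[Pic74]{Pic74}
P.~F. Pickel, \emph{Metabelian groups with the same finite quotients}, Bull. Austral. Math. Soc. \textbf{11} (1974), 115--120.

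\bibitem[PT86]{PT86}
V.~P. Platonov and O.~I. Tavgen, \emph{On Grothendieck's problem of profinite completions of groups}, Dokl. Akad. Nauk SSSR \textbf{288} (1986), 1054--1058.

\bibitem[SW91]{SW91}
G.~Sabbagh and J.~S. Wilson, \emph{Polycyclic groups, finite images, and elementary equivalence}, Arch. Math. (Basel) \textbf{57} (1991), 221--227.

\bibitem[SR22]{SR22}
Y.~Santos Rego, \emph{On the finiteness length of some soluble linear groups}, Canad. J. Math. \textbf{74} (2022); arXiv:1901.06704.

\end{thebibliography}

\end{document}
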